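\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbf{C}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\title[Uniqueness of regular tangent cones]{Uniqueness of regular tangent cones for unstable and branched minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

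\begin{abstract}
We prove that a regular tangent cone of any multiplicity, at a point or at infinity, of an immersed minimal hypersurface $M^n$ is unique, provided the Morse index is bounded on dyadic annuli and the singular set has finite $(n-2)$-measure in the cylindrical metric. This removes stability from a theorem of Edelen--Minter and permits branch points. When $n\leq 7$ and the singular set is $\H^{n-2}$-null, logarithmic growth of the index gives uniqueness with no hypothesis on the cone. An example in $\R^4$ shows that the logarithmic rate of convergence cannot be improved to a power.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a minimal submanifold of Euclidean space, defined either near the origin or, with Euclidean area growth, outside a ball. The rescalings $r^{-1}M$ subconverge to cones as $r\to0$ (resp.\ $r\to\infty$), and a basic question is whether only one such \emph{tangent cone} can occur. Call a cone \emph{regular} if its link is smooth and embedded. If some tangent cone is regular and has multiplicity one, then it is unique, by Allard--Almgren \cite{AA81} in the integrable case and by Simon \cite{Sim83} in general. Multiplicity one is needed in order to write $M$ as a smooth graph over the cone. In higher multiplicity the sheets of $M$ may be joined by necks or along branch sets.

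Edelen--Minter \cite{EM24} proved uniqueness of regular tangent cones of any multiplicity, with a logarithmic rate, for immersed hypersurfaces which are \emph{stable} and whose non-immersed singular set satisfies $\H^{n-2}(\sing(M))=0$. By a theorem of Bellettini \cite{Bel23}, these two hypotheses rule out necks and branch points, so that $M$ is a smooth multi-valued graph wherever it is close to the cone. The regularity theory of stable immersions has since advanced considerably, both without branch points \cite{MX26} and with them \cite{WZ26, Sta26, Luc26}. These works describe $M$ near hyperplanes and unions of hyperplanes. As far as we know, no uniqueness theorem for a curved cone of higher multiplicity has allowed either necks or branch points.

Our main theorem allows both. We write $A_{R,\rho}=B_R\setminus\overline B_\rho$ and $\ind$ for the Morse index, and we compare varifolds using
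\[
\bd(V,W):=\sup\Big\{\Big|\int\phi\,d\|V\|-\int\phi\,d\|W\|\Big| : \phi\in C^1_c(A_{4,1/2}),\ |D\phi|\leq1\Big\}.
\]
Hypersurfaces are always two-sided. Our other conventions are in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:1}
Let $M^n$ be an immersed minimal hypersurface in $B_1\subset\R^{n+1}$ (resp.\ in $\R^{n+1}\setminus\overline B_1$). Assume that
\begin{equation}\label{E:index}
\ind(M\cap A_{2r,r})=O(1)\qquad\text{as }r\to0\ (\text{resp. }r\to\infty),
\end{equation}
and that
\begin{equation}\label{E:thin}
\int_{\sing(M)\setminus\{0\}}|x|^{2-n}\,d\H^{n-2}<\infty.
\end{equation}
If $q|\BC|$ is a tangent cone to $M$ at $0$ (resp.\ at infinity), with $\BC$ regular and $q\in\Z_{\geq1}$, then it is the only one. Moreover there is $\gamma=\gamma(\BC,q)>0$ such that
\[
\bd(r^{-1}M,q|\BC|)\leq|\log r|^{-\gamma}
\]
for all sufficiently small (resp.\ large) $r$.
\end{theorem}

\begin{remark*}
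The setting of \cite[Theorem 1.1]{EM24} is the case in which the left sides of \eqref{E:index} and \eqref{E:thin} both vanish. Condition \eqref{E:index} is necessary for the smooth convergence obtained there. It allows $M$ to have infinite index and $\BC$ to be unstable, whereas stability forces $\BC$ to be flat when $n\leq6$. At infinity, \eqref{E:thin} holds whenever $\H^{n-2}(\sing(M))<\infty$.
\end{remark*}

\begin{remark*}
One would like to drop \eqref{E:index} and \eqref{E:thin} altogether, and we do not achieve this. Even for stable $M$, Theorem \ref{thm:1} leaves open the case of a branch set with positive $(n-2)$-dimensional density at the vertex.
\end{remark*}

Without branch points the hypothesis on the cone can be weakened. We say an integral cone is an \emph{immersed regular cone} if, near each nonzero point of its support, it is a finite sum of smooth embedded minimal submanifolds. The summands may be repeated and may touch to any order.

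\begin{theorem}\label{thm:2}
Let $M$ be as in Theorem \ref{thm:1}, with \eqref{E:index} holding and $\H^{n-2}(\sing(M))=0$. If some tangent cone $\BC$ at $0$ (resp.\ at infinity) is an immersed regular cone, then it is the only one, and $\bd(r^{-1}M,\BC)=O(|\log r|^{-\gamma})$ for some $\gamma>0$.
\end{theorem}

In low dimensions nothing need be assumed about the cone, and \eqref{E:index} is only needed on average. There is a companion statement in every dimension and codimension. Put $\Omega_r=A_{1/2,r}$ for small $r$ and $\Omega_r=A_{r,2}$ for large $r$.

\begin{theorem}\label{thm:3}
Let $M^n$ be an immersed minimal submanifold of $B_1\subset\R^N$ (resp.\ of $\R^N\setminus\overline B_1$, with $\liminf_{r\to\infty}r^{-n}\H^n(M\cap A_{2r,r})<\infty$). Suppose that one of the following holds as $r\to0$ (resp.\ $r\to\infty$):
\begin{enumerate}
\item[(i)] $N=n+1\leq8$, $\H^{n-2}(\sing(M))=0$, and $\ind(M\cap\Omega_r)=O(|\log r|)$;
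\item[(ii)] $\sing(M)\subset\{0\}$ and $\int_{M\cap\Omega_r}|A_M|^n=O(|\log r|)$.
\end{enumerate}
Then $M$ has a unique tangent cone $\BC$ at $0$ (resp.\ at infinity). It is an immersed regular cone, and $\bd(r^{-1}M,\BC)=O(|\log r|^{-\gamma})$ for some $\gamma>0$.
\end{theorem}

For surfaces in $\R^3$, a criterion of a different kind was given by Gallagher \cite{Gal17}.

Finally, the logarithm in these theorems cannot be replaced by a power, even for an integrable cone. Recall that every Jacobi field of the Clifford torus comes from a rotation.

\begin{theorem}\label{thm:4}
Let $\BC\subset\R^4$ be the cone over the Clifford torus. There is a smooth immersed minimal hypersurface $M$ in $\R^4\setminus\overline B_1$ which satisfies \eqref{E:index}, has tangent cone $5|\BC|$ at infinity, and obeys
\[
\sup_{x\in M\cap\del B_r}r^{-1}\dist(x,\BC)=(c+o(1))(\log r)^{-1/2}\qquad\text{for some }c>0.
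\]
\end{theorem}

\textbf{Overview of the Proof.} Our hypotheses do not provide a graphical representation of $M$ across scales, so we do not work with an equation on a long cylinder as in \cite{Sim83, EM24}. Let $d_k$ be the change of the density ratio across the $k$th dyadic annulus, and let $\mu_k$ be the scale-invariant $\H^{n-2}$-measure of the singular set there. Our main estimate, valid whenever $M$ is close to $q|\BC|$ at this scale, is
\begin{equation}\label{E:main}
\sum_{j>k}d_j\leq K\big(\sqrt{d_k}+\mu_k\big)^{1+\theta}.
\end{equation}
By monotonicity it suffices to prove this on a \emph{single} sphere in the annulus. Elsewhere only stationarity is used, which is why necks do no harm.

The index bound provides a thin stable annulus, by the pigeonhole argument familiar from compactness theorems such as \cite{Sha17}. There \cite{Bel23} shows that a spherical slice of $M$ is a branched cover of the link. If the branch set has measure $\mu$, we turn this into an unbranched cover by cutting along a set of size $\mu^{(n-2)/(n-3)}$ (Lemma \ref{lem:cover}). We then prove a \L ojasiewicz--Simon inequality whose error is \emph{linear} in the size of the cut (Proposition \ref{prop:ls}). Together these give the superlinear power of $\mu_k$ in \eqref{E:main}.

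The use of the finitely many $q$-fold covers of the link is due to Edelen--Minter \cite{EM24}. The finite-dimensional reduction and the way convergence is extracted from a \L ojasiewicz inequality are due to Simon \cite{Sim83, Sim96}. \L ojasiewicz inequalities with errors from a cutoff have been used for noncompact shrinkers in \cite{CM15, CS21}. The construction for Theorem \ref{thm:4} follows the method of Adams--Simon \cite{AS88}.

\subsection{Organization}
Section \ref{sec:prelim} contains notation, the covering lemma and the \L ojasiewicz--Simon inequality. Section \ref{sec:estimates} shows that \eqref{E:main} implies convergence. Theorem \ref{thm:1} is proved in Section \ref{sec:1}, Theorems \ref{thm:2} and \ref{thm:3} in Section \ref{sec:23}, and Theorem \ref{thm:4} in Section \ref{sec:4}.

\section{Preliminaries and Notation}\label{sec:prelim}

Throughout, $n\geq2$ and $m=n-1$. An \emph{immersed minimal submanifold} of an open set $\Omega\subset\R^N$ is a smooth $n$-manifold $M$ with a proper minimal immersion into $\Omega\setminus\sing(M)$, where $\sing(M)$ is closed in $\Omega$ and lies in the closure of the image. We require the area to be locally finite in $\Omega$ and the associated varifold to be stationary in $\Omega$. Integrals and areas are computed on the abstract manifold, so they count multiplicity. We write $x=x^T+x^\perp$ for the tangential and normal parts of the position vector, and $A_M$ for the second fundamental form.

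For a hypersurface and an open set $W$, $\ind(M\cap W)$ is the supremum of the dimensions of subspaces of $C_c^\infty(M\cap W)$ on which $\int|\nabla\phi|^2-|A_M|^2\phi^2$ is negative definite. It is superadditive over disjoint open sets, and $M$ is \emph{stable} in $W$ if it vanishes.

\subsection{Monotonicity and slices}
Let $M$ be defined in $B_1$ (resp.\ $\R^N\setminus\overline B_1$). Testing stationarity with radial vector fields shows that
\begin{equation}\label{E:flux}
\Phi(r)=r^{-n}\int_{M\cap\del B_r}|x^T|\qquad\text{for a.e. }r,
\end{equation}
where $\Phi\geq0$ is a continuous function satisfying, for $s<r$,
\begin{equation}\label{E:mono}
r^n\Phi(r)-s^n\Phi(s)=n\H^n(M\cap A_{r,s}),\qquad \Phi(r)-\Phi(s)=n\int_{M\cap A_{r,s}}\frac{|x^\perp|^2}{|x|^{n+2}}.
\end{equation}
The coarea formula gives $\Phi(r)\leq2r^{-n}\H^n(M\cap A_{2r,r})$. Hence, in each of Theorems \ref{thm:1}--\ref{thm:3}, $\Phi$ has a finite limit $\Phi_*$ as $r\to0$ (resp.\ $r\to\infty$), and the rescalings $r^{-1}M$ have locally bounded mass in $\R^N\setminus\{0\}$. Their subsequential limits are stationary integral cones, whose links have mass $\Phi_*$. A sequence of rescalings converges to such a cone if and only if it does so with respect to $\bd$.

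Let $\rho_k=2^{-k}$ (resp.\ $2^k$), and set
\[
M_k=\rho_k^{-1}M,\qquad d_k=n\int_{M_k\cap A_{2,1}}\frac{|x^\perp|^2}{|x|^{n+2}},\qquad E_k=\sum_{j\geq k}d_j .
\]
Thus $E_k\downarrow0$. For $\phi\in C_c^1(A_{4,1/2})$, stationarity applied to the field $\phi x$ gives
\[
r\frac{d}{dr}\int_{r^{-1}M}\phi=-\int_{r^{-1}M}(n\phi+x\cdot D\phi)=-\int_{r^{-1}M}x^\perp\cdot D\phi.
\]
By Cauchy--Schwarz, for large $k$,
\begin{equation}\label{E:drift}
\bd(r^{-1}M,M_k)\leq C\sum_{|j-k|\leq2}\sqrt{d_j}\qquad\text{if }\rho_k/2\leq r\leq2\rho_k.
\end{equation}

A \emph{slice} of $M_k$ is $\Gamma=(r^{-1}M_k)\cap\del B_1$, where $r\in(1,2)$, the intersection is transverse, and \eqref{E:flux} holds at the radius $r\rho_k$. We have $E_{k+1}\leq|\Phi(r\rho_k)-\Phi_*|$ by \eqref{E:mono}, and $0\leq1-|x^T|\leq|x^\perp|^2$ on $\Gamma$. Therefore
\begin{equation}\label{E:slice}
E_{k+1}\leq|\H^m(\Gamma)-\Phi_*|+\int_\Gamma|x^\perp|^2.
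\end{equation}
Wherever $|x^T|\geq1/2$, the mean curvature of $\Gamma$ in the unit sphere satisfies
\begin{equation}\label{E:H}
|H_\Gamma|\leq C(n)\big(|x^\perp|+|\nabla^\perp x^\perp|\big),
\end{equation}
the right side being computed on $r^{-1}M_k$. To see this, let $\eta=x^T/|x^T|$ and let $A$ be the second fundamental form of $r^{-1}M_k$. By minimality the Euclidean mean curvature of $\Gamma$ has the form $-A(\eta,\eta)+h\eta$. Its inner product with $x$ is $-m$, so $|h|\leq C(1+|A(\eta,\eta)|)$, and its component orthogonal to $x$ is $H_\Gamma$. The component of $\eta$ orthogonal to $x$ has length $|x^\perp|$, and $\nabla^\perp_\eta x^\perp=-A(\eta,x^T)$. This proves \eqref{E:H}.

\subsection{Stable hypersurfaces}
We use two regularity theorems. In the first, $Q_s=B_s^n\times(-s,s)$ and $\nu$ is the unit normal.

\begin{theorem}[{\cite[Theorem 4]{Bel23}}]\label{thm:bel}
There are $\eps(n),C(n)>0$ with the following property. Let $M$ be a stable immersed minimal hypersurface in $Q_{2s}$ whose singular set has locally finite $\H^{n-2}$-measure, and let $g^2=1-(\nu\cdot e_{n+1})^2$. If $s^{-n}\int_{M\cap Q_s}g^2\leq\eps(n)$, then
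\[
\sup_{M\cap Q_{s/2}}g^2\leq C(n)s^{-n}\int_{M\cap Q_s}g^2.
\]
\end{theorem}

\begin{theorem}[{\cite[Theorems A and B]{MX26}}]\label{thm:mx}
Let $M_j$ be stable immersed minimal hypersurfaces in an open set $W\subset\R^{n+1}$, with $\H^{n-2}(\sing(M_j))=0$, converging as varifolds to $V$. Let $S$ be the set of points of the support near which $V$ is not a finite sum of smooth embedded minimal hypersurfaces. Then $\dim_\H S\leq n-7$, and $S=\emptyset$ if $n\leq6$. Near any compact subset of $W\setminus S$, for large $j$, the $M_j$ extend across their singular sets to smooth proper immersions with uniformly bounded curvature.
\end{theorem}

\subsection{Coverings with a small branch set}
Coverings may be disconnected. A closed manifold has only finitely many $q$-fold coverings up to isomorphism, since its fundamental group is finitely generated (cf.\ \cite[Lemma 2.1]{EM24}). For a Lipschitz function $\chi:\Sigma\to[0,1]$ on a closed Riemannian manifold, put
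\[
\lambda(\chi):=\int_\Sigma(1-\chi)+|\nabla\chi|.
\]

\begin{lemma}\label{lem:cover}
Let $\Sigma$ be a closed Riemannian manifold of dimension $m\geq3$, and let $q\geq1$. There are $\mu_*,C>0$, depending on $\Sigma$ and $q$, such that the following holds. Suppose $Z\subset\Sigma$ is closed, $\H^{m-2}(Z)<\mu\leq\mu_*$, and $X\to\Sigma\setminus Z$ is a $q$-fold covering. Then there are a $q$-fold covering $\Sigma'\to\Sigma$, an open set $U\subset\Sigma\setminus Z$ over which $X$ and $\Sigma'$ are isomorphic, and a Lipschitz $\chi:\Sigma\to[0,1]$ with compact support in $U$, such that
\[
\lambda(\chi)\leq C\mu^{\frac{m-1}{m-2}}.
\]
\end{lemma}

\begin{proof}
Cover $Z$ by finitely many balls $B(z_a,s_a)$ with $z_a\in Z$ and $\sum_as_a^{m-2}\leq C\mu$. Let $h=\Lambda\mu^{1/(m-2)}$, where $\Lambda=\Lambda(\Sigma,q)$ is large and in particular $s_a\leq h$. Until $\Lambda$ is fixed in Step 2, constants do not depend on it. We take $\mu_*$ so small that $h\leq1$ and normal coordinates are $2$-bi-Lipschitz on balls of radius $30h$.

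Let $\{c_i\}$ be a maximal $h$-separated set and write $D_i^t=B(c_i,th)$. The $D_i^1$ cover $\Sigma$ and the $D_i^8$ have bounded overlap. So the numbers $\omega_i=\sum_{z_a\in D_i^8}s_a^{m-2}$ satisfy $\sum_i\omega_i\leq C\mu$.

\emph{Step 1: local trivializations.} We average over centres of projection, as in the deformation theorem \cite{FF60}. Work in normal coordinates at $c_i$. For $p\in D_i^7\setminus Z$, let $W_i$ be the set of $x\in D_i^7$ such that the segment $[p,x]$ misses $Z$. This set is open and star-shaped, so $X$ is trivial over it. Each point of $D_i^7\setminus W_i$ lies within distance
\[
t_a=28hs_a/|p-z_a|
\]
of the line through $p$ and $z_a$, for some $z_a\in D_i^8$. Let $\zeta^a$ be the function of the distance to this line which equals $1$ on $[0,2t_a]$, vanishes on $[3t_a,\infty)$, and is affine in between. Then
\[
\int_{D_i^7}h^{-1}\zeta^a+|\nabla\zeta^a|\leq Ch\,t_a^{m-2}.
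\]
The mean of $t_a^{m-2}$ over $p\in D_i^7$ is at most $Cs_a^{m-2}$. We can therefore fix $p$ so that $\zeta_i=\max_a\zeta^a$ (zero if there is no such $a$) satisfies
\begin{equation}\label{E:zeta}
\int_{D_i^7}h^{-1}\zeta_i+|\nabla\zeta_i|\leq Ch\omega_i.
\end{equation}
Note that $\zeta_i=1$ near $D_i^7\setminus W_i$. Fix a trivialization of $X$ over each $W_i$.

\emph{Step 2: a constant cocycle.} Write $i\sim j$ if $D_i^2\cap D_j^2\neq\emptyset$, allowing $i=j$. Let $D_{ij}$ be a ball of radius $5h$ centred in this intersection, so that $D_i^3\cup D_j^3\subset D_{ij}\subset D_i^7\cap D_j^7$. The transition function $g_{ij}$ is a locally constant map from $W_i\cap W_j$ to the $q\times q$ permutation matrices. Thus $G=(1-\zeta_i)(1-\zeta_j)g_{ij}$, extended by zero, is Lipschitz on $D_{ij}$. If $\bar G$ is its mean, the Poincar\'e inequality and \eqref{E:zeta} give
\[
\int_{D_{ij}}|G-\bar G|\leq Ch^2(\omega_i+\omega_j).
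\]
Let $\sigma_{ij}$ be a permutation matrix nearest to $\bar G$, and define the Lipschitz function
\[
\xi_{ij}=1-(1-\zeta_i)(1-\zeta_j)\mathbf 1_{\{g_{ij}=\sigma_{ij}\}}\qquad\text{on }D_{ij}.
\]
Where $g_{ij}$ is defined and differs from $\sigma_{ij}$ we have $1\leq|g_{ij}-\sigma_{ij}|\leq2|g_{ij}-\bar G|$. It follows that $\xi_{ij}\leq2|G-\bar G|+C(\zeta_i+\zeta_j)$ on all of $D_{ij}$. Also $|\nabla\xi_{ij}|\leq|\nabla\zeta_i|+|\nabla\zeta_j|$. Hence
\begin{equation}\label{E:xi}
\int_{D_{ij}}h^{-1}\xi_{ij}+|\nabla\xi_{ij}|\leq Ch(\omega_i+\omega_j).
\end{equation}
Any point with $\xi_{ij}<1$ lies in $W_i\cap W_j$ and has $g_{ij}=\sigma_{ij}$.

Suppose $x\in D_i^2\cap D_j^2\cap D_k^2$. By \eqref{E:xi}, the integral of $\xi_{ij}+\xi_{jk}+\xi_{ik}$ over $B(x,h)$ is at most $Ch^2\mu=C\Lambda^{2-m}h^m$. Fix $\Lambda$ so that this is less than the volume of the ball. All three functions are then less than $1$ at some point, and so $\sigma_{ij}\sigma_{jk}=\sigma_{ik}$. The $\sigma_{ij}$ are therefore the transition functions of a $q$-fold covering $\Sigma'\to\Sigma$, trivialized over the sets $D_i^2$.

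\emph{Step 3: the cutoff.} Choose $\eta_i:\Sigma\to[0,1]$ supported in $D_i^2$, equal to $1$ on $D_i^1$, with $|\nabla\eta_i|\leq2/h$. Set
\[
\chi_0=\prod_{i\sim j}(1-\eta_i\eta_j\xi_{ij}),\qquad U=\{\chi_0>0\},\qquad\chi=\max\{2\chi_0-1,0\}.
\]
We have $U\cap D_i^1\subset W_i$, and $g_{ij}=\sigma_{ij}$ on $U\cap D_i^1\cap D_j^1$. So $X$ and $\Sigma'$ are isomorphic over $U$. Summing \eqref{E:xi} gives $\lambda(\chi)\leq2\lambda(\chi_0)\leq Ch\mu$, as required.
\end{proof}

\subsection{A \L ojasiewicz--Simon inequality with a cutoff}
Let $\Sigma^m$ be a closed manifold minimally immersed in $S^{N-1}$. The graph of a small section $u$ of its normal bundle is the immersion $(x+u)/\sqrt{1+|u|^2}$. Its area element is $F(x,Ju)$, where $Ju=(u,\nabla u)$. Here $F$ is smooth, is analytic in $Ju$, and its Hessian in the variable $\nabla u$ at $Ju=0$ is the identity. We suppress $x$ and write $F',F''$ for derivatives in $Ju$. Define $\CM(u)$ by
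\[
\int F'(Ju)\cdot J\phi=-\int\CM(u)\cdot\phi
\]
for compactly supported $\phi$. Then $\CM(0)=0$, and $|\CM(u)|\leq C|H|$, where $H$ is the mean curvature of the graph in the sphere. Let $L_v$ be the linearization of $\CM$ at $v$, let $\CK=\ker L_0$, and let $\Pi$ be the $L^2$ projection onto $\CK$.

We recall the Lyapunov--Schmidt reduction (see \cite{Sim83} and \cite[Chapter 3]{Sim96}). The implicit function theorem gives an analytic map $\Psi$ from a neighbourhood of $0\in\CK$ to the $C^{2,1/2}$ sections, with
\[
\Psi(0)=0,\qquad\Pi\Psi(y)=y,\qquad\CM(\Psi(y))\in\CK.
\]
The function $f(y)=\int_\Sigma F(J\Psi(y))$ is analytic. So \L ojasiewicz's inequality gives $\theta\in(0,1)$ with
\begin{equation}\label{E:loj}
|f(y)-\H^m(\Sigma)|\leq C|\nabla f(y)|^{1+\theta}\qquad\text{for }y\text{ near }0.
\end{equation}

\begin{prop}\label{prop:ls}
There are $\eps,C>0$ and $\theta\in(0,1)$, depending only on the immersion $\Sigma$, such that the following holds. Let $U\subset\Sigma$ be open, let $u$ be a $C^2$ normal section over $U$ with $|Ju|\leq\eps$, and let $\chi:\Sigma\to[0,1]$ be Lipschitz with compact support in $U$. Then
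\[
\Big|\int_U\chi F(Ju)-\H^m(\Sigma)\Big|\leq C\|\CM(u)\|_{L^2(U)}^{1+\theta}+C\lambda(\chi).
\]
\end{prop}

Since the left side is bounded, the inequality persists if $\theta$ is decreased.

\begin{proof}
Write $e=\|\CM(u)\|_{L^2(U)}$ and $\lambda=\lambda(\chi)$. We may assume $e,\lambda\leq1$. Set
\[
y=\Pi(\chi u),\qquad v=\Psi(y),\qquad w=u-v,\qquad D^2=\int\chi|Jw|^2,\qquad D_0^2=\int\chi|w|^2.
\]
Then $|v|_{C^2}\leq C\eps$ and $|Jw|\leq C\eps$. Since $\Pi(\chi w)=\Pi((1-\chi)v)$ and $\CK$ is finite-dimensional,
\begin{equation}\label{E:orth}
\Big|\int\chi w\cdot\xi\Big|\leq C\lambda\|\xi\|_{L^2}\qquad\text{for all }\xi\in\CK.
\end{equation}
For a bounded $C^1$ section $\phi$ over $U$, testing the definitions of $\CM(u)$ and $\CM(v)$ with $\chi\phi$ gives
\begin{equation}\label{E:test}
\int\chi\big(F'(Ju)-F'(Jv)\big)\cdot J\phi=\int\chi\,\CM(v)\cdot\phi+O\big(e\|\chi\phi\|_{L^2}+\lambda\sup|\phi|\big).
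\end{equation}

\emph{Step 1: $D^2\leq C(e^2+\lambda)$.} Take $\phi=w$ in \eqref{E:test}. For small $\eps$ the integrand on the left is at least $\chi(\frac12|\nabla w|^2-C|w|^2)$. Applying \eqref{E:orth} to $\xi=\CM(v)$, we get
\begin{equation}\label{E:cacc}
D^2\leq C(D_0^2+e^2+\lambda).
\end{equation}
Next let $\psi\perp\CK$ solve $L_0\psi=\chi w-\Pi(\chi w)$ on $\Sigma$. Then $\|\psi\|_{W^{1,2}}\leq CD_0$. The right side of this equation is bounded, so $W^{2,p}$ estimates also give $|\psi|_{C^1}\leq C$. Using \eqref{E:orth} and integrating by parts,
\[
D_0^2=\int|\chi w|^2+O(\lambda)=\int\chi w\cdot L_0\psi+O(\lambda)=-\int\chi F''(0)[Jw,J\psi]+O(\lambda).
\]
Now $F'(Ju)-F'(Jv)=F''(0)Jw+O(\eps|Jw|)$. Also $\int\chi\,\CM(v)\cdot\psi=O(\lambda)$, because $\psi\perp\CK$. So \eqref{E:test} with $\phi=\psi$ yields
\[
D_0^2\leq C\eps DD_0+CeD_0+C\lambda.
\]
Insert this in \eqref{E:cacc} and use $D_0\leq D$. For small $\eps$ the claim follows.

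\emph{Step 2: $|\nabla f(y)|\leq C(e+\lambda)$.} Let $\xi\in\CK$ be a unit vector and take $\phi=D\Psi(y)\xi$, so that $|\phi|_{C^2}\leq C$. Differentiating $\CM(\Psi(y))\in\CK$ shows that $L_v\phi\in\CK$. By Taylor's theorem and \eqref{E:orth}, the left side of \eqref{E:test} equals
\[
\int\chi F''(Jv)[Jw,J\phi]+O(D^2)=-\int\chi w\cdot L_v\phi+O(\lambda+D^2)=O(\lambda+D^2).
\]
The right side equals $-\nabla f(y)\cdot\xi+O(e+\lambda)$. The claim follows from Step 1.

\emph{Step 3.} In the same way,
\begin{align*}
\int\chi F(Ju)&=\int\chi F(Jv)+\int\chi F'(Jv)\cdot Jw+O(D^2)\\
&=f(y)-\int\chi w\cdot\CM(v)+O(\lambda+D^2)=f(y)+O(e^2+\lambda).
\end{align*}
Now apply \eqref{E:loj} and Step 2.
\end{proof}

\section{Estimates}\label{sec:estimates}

In this section $M$ is any immersed minimal submanifold with $\Phi_*<\infty$. Fix $\theta\in(0,1)$, $K<\infty$, and a summable sequence $\mu_k\geq0$. Call $k$ \emph{good} if \eqref{E:main} holds, that is, if
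\[
E_{k+1}\leq K\big(\sqrt{d_k}+\mu_k\big)^{1+\theta}.
\]

\begin{prop}\label{prop:decay}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] for every large integer $T$, at least half of the integers in $[T,2T)$ are good;
\item[(b)] for some tangent cone $\BC$ and some $\delta>0$, every large $k$ with $\bd(M_k,\BC)<\delta$ is good.
\end{enumerate}
Then $M$ has a unique tangent cone $\BC$, and $\bd(r^{-1}M,\BC)=O(|\log r|^{-\theta/2})$.
\end{prop}

\begin{proof}
Constants here may depend on $M$. Assume (a). By Cauchy--Schwarz,
\begin{equation}\label{E:block}
\sum_{T\leq k<2T}\sqrt{d_k}\leq\sqrt{TE_T}.
\end{equation}
So some good $k\in[T,2T)$ has $\sqrt{d_k}+\mu_k\leq CT^{-1}(\sqrt{TE_T}+1)$. Since $E_{2T}\leq E_{k+1}$, the quantity $a_T=T^{1+\theta}E_T$ satisfies
\[
a_{2T}\leq C(1+a_T)^{(1+\theta)/2}.
\]
The exponent is less than one, so $a_T$ is bounded along the powers of $2$. For such $T$ the right side of \eqref{E:block} is at most $CT^{-\theta/2}$. Summing gives $\sum_{j\geq k}\sqrt{d_j}\leq Ck^{-\theta/2}$, and the conclusion follows from \eqref{E:drift}.

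Now assume (b). We show that every large $k$ is good, which gives (a). Let $\beta=\theta/(1+\theta)$. If $k$ is large and good and $\sqrt{d_k}>\mu_k$, then $E_k=E_{k+1}+d_k\leq Cd_k^{(1+\theta)/2}$. By concavity, $E_k^\beta-E_{k+1}^\beta\geq\beta E_k^{\beta-1}d_k\geq\sqrt{d_k}/C$. Thus every large good $k$ satisfies
\begin{equation}\label{E:step}
\sqrt{d_k}\leq\mu_k+C(E_k^\beta-E_{k+1}^\beta).
\end{equation}
As $\BC$ is a tangent cone, \eqref{E:drift} provides arbitrarily large $k_0$ with $\bd(M_{k_0},\BC)<\delta/2$. If $k_0,\dots,k-1$ are good, then \eqref{E:drift} and \eqref{E:step} give
\[
\bd(M_k,M_{k_0})\leq C\sum_{j=k_0-2}^{k+1}\sqrt{d_j}\leq C\Big(E_{k_0-2}^{1/2}+E_{k_0}^\beta+\sum_{j\geq k_0}\mu_j\Big).
\]
This is less than $\delta/2$ if $k_0$ was chosen large enough. So $k$ is good, and we conclude by induction.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:1}

Let $\Sigma$ be the link of $\BC$. It is connected, because any two closed minimal hypersurfaces of $S^n$ intersect, and $\Phi_*=q\H^m(\Sigma)$. Put
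\[
S_k=\sing(M_k),\qquad\mu_k=\H^{n-2}(S_k\cap A_{2,1}).
\]
By \eqref{E:thin}, $\sum_k\mu_k<\infty$. Choose $\eps$ and $\theta$ so that Proposition \ref{prop:ls} holds on each of the finitely many $q$-fold covers of $\Sigma$, and so that $\theta\leq1/n$. These numbers depend only on $\BC$ and $q$. We will verify hypothesis (b) of Proposition \ref{prop:decay} for the cone $q|\BC|$. The theorem then follows with $\gamma=\theta/4$.

\emph{Step 1: a stable annulus.} Let $I$ be an integer bounding $\ind(M_k\cap A_{2,1})$ for large $k$, and let $\tau=1/(8I+8)$. Divide $A_{2,1}$ into $I+1$ concentric annuli of width $8\tau$. By superadditivity $M_k$ is stable in one of them. Call its middle radius $a$ and write $R_j=\{x:||x|-a|<j\tau\}$, so that $M_k$ is stable in $R_4$. For $x$ near $\BC$, let $\pi(x)\in\Sigma$ be the point nearest to $x/|x|$.

We claim that for each $\eps_1>0$ there is $\delta>0$ with the following property. If $k$ is large and $\bd(M_k,q|\BC|)<\delta$, then
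\begin{equation}\label{E:close}
\begin{gathered}
\dist(x,\BC)+\dist(T_xM_k,T_{\pi(x)}\BC)<\eps_1\quad\text{on }M_k\cap R_3,\\
|\H^n(M_k\cap R_3)-q\H^n(\BC\cap R_3)|<\eps_1.
\end{gathered}
\end{equation}
It is enough to check this along a subsequence for which $M_k\to q|\BC|$ and $a$ is fixed. The masses converge, and by monotonicity the supports converge locally in the Hausdorff distance. Fix $p\in\BC\cap\overline R_3$ and a small $s>0$, and use coordinates centred at $p$ in which $T_p\BC$ is horizontal. Varifold convergence gives
\[
\limsup_k\, s^{-n}\int_{M_k\cap Q_s}g^2\leq C(\BC,q)s^2.
\]
By Theorem \ref{thm:bel}, $g^2\leq Cs^2$ on $M_k\cap Q_{s/2}$ for large $k$. Taking $s$ small and covering $\BC\cap\overline R_3$ by finitely many such cylinders proves the claim.

From now on $k$ is large and \eqref{E:close} holds, with $\eps_1$ small depending on $\BC,q,I$. Constants $C$ depend only on $\BC,q,I$.

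\emph{Step 2: the covering.} By \eqref{E:close}, $P(x)=|x|\pi(x)$ is a local diffeomorphism from $M_k\cap R_3$ to $\BC\cap R_3$, with Jacobian $1+O(\eps_1)$. The set $P(S_k\cap R_3)$ is closed in $\BC\cap R_3$ and has finite $\H^{n-2}$-measure. So its complement is connected, and its preimage in $M_k$ is a null set. Over the complement $P$ is proper, and hence is a finite covering. The area formula and \eqref{E:close} show that the degree is $q$.

\emph{Step 3: the radial Jacobi field.} We claim that
\begin{equation}\label{E:jacobi}
\int_{M_k\cap R_1}|x^\perp|^2+|\nabla^\perp x^\perp|^2\leq Cd_k.
\end{equation}
By \eqref{E:close}, we can cover $M_k\cap R_1$ by a bounded number of balls $B_s(p)$ of a fixed radius, such that $B_{2s}(p)\subset R_3$ and $|\nu\cdot e|>1/2$ on $M_k\cap B_{2s}(p)$ for some unit vector $e$. In such a ball, choose the sign of $\nu$ on each component so that $b=\nu\cdot e-1/2$ is positive. Writing $A=A_{M_k}$, we have
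\[
\Delta b=-|A|^2\,\nu\cdot e\leq-2|A|^2b.
\]
Multiplying by $\phi^2/b$ and integrating by parts gives the improved stability inequality $2\int|A|^2\phi^2\leq\int|\nabla\phi|^2$, for Lipschitz $\phi$ with compact support in $M_k\cap B_{2s}(p)$. The function $w=x\cdot\nu$ solves $\Delta w+|A|^2w=0$, so
\[
\int w^2|\nabla\phi|^2=\int|\nabla(w\phi)|^2-|A|^2w^2\phi^2\geq\frac12\int|\nabla(w\phi)|^2.
\]
Consequently
\begin{equation}\label{E:cacc2}
\int\phi^2|\nabla w|^2\leq6\int w^2|\nabla\phi|^2.
\end{equation}

This extends to all $\phi\in C_c^1(B_{2s}(p))$ by the usual capacity argument. Indeed, the compact set $S_k\cap\operatorname{spt}\phi$ has finite $\H^{n-2}$-measure and $M_k$ has bounded area ratios. Covering this set by small balls gives cutoffs which vanish near it, equal $1$ outside an arbitrarily small neighbourhood of it, and have uniformly bounded Dirichlet energy on $M_k$. The average of $j$ such cutoffs with disjointly supported gradients has energy $O(1/j)$. Multiply $\phi$ by these averages, and use the boundedness of $w$ and Fatou's lemma. Summing \eqref{E:cacc2} over the balls now proves \eqref{E:jacobi}.

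\emph{Step 4: the slice.} If $n\geq3$, Eilenberg's inequality gives $\int_1^2\H^{n-3}(S_k\cap\del B_r)\,dr\leq C\mu_k$. Combining this with \eqref{E:jacobi}, the coarea formula and \eqref{E:H}, we find $r\in(a-\tau,a+\tau)$ such that the slice $\Gamma=(r^{-1}M_k)\cap\del B_1$ and the closed set $Z=\pi(S_k\cap\del B_r)$ satisfy
\begin{equation}\label{E:goodslice}
\int_\Gamma|x^\perp|^2+|H_\Gamma|^2\leq Cd_k,\qquad\H^{n-3}(Z)\leq C\mu_k\quad(\text{if }n\geq3).
\end{equation}
By Step 2, $X=\Gamma\setminus\pi^{-1}(Z)$ is a $q$-fold covering of $\Sigma\setminus Z$. It has full measure in $\Gamma$, since $\pi:\Gamma\to\Sigma$ is a local diffeomorphism. By \eqref{E:close} it is locally a normal graph over $\Sigma$, with $|Ju|\leq C\eps_1\leq\eps$.

Suppose first that $n\geq4$. As $\mu_k\to0$, we may apply Lemma \ref{lem:cover} with any $\mu\in(C\mu_k,\mu_*]$. Let $U'$ and $\chi'$ be the lifts of $U$ and $\chi$ to $\Sigma'$. The isomorphism over $U$ exhibits the part of $\Gamma$ above $U$ as the graph of a single-valued section $u$ over $U'$. Since $F$ is bounded and $X$ has $q$ sheets,
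\[
\Big|\H^m(\Gamma)-\int_{U'}\chi'F(Ju)\Big|\leq C\lambda(\chi).
\]
Moreover $\H^m(\Sigma')=\Phi_*$, $\lambda(\chi')=q\lambda(\chi)$, and $\|\CM(u)\|^2_{L^2(U')}\leq Cd_k$. Apply Proposition \ref{prop:ls} on $\Sigma'$, use \eqref{E:slice} and \eqref{E:goodslice}, and let $\mu\downarrow C\mu_k$. The result is
\begin{equation}\label{E:final}
E_{k+1}\leq Cd_k^{\frac{1+\theta}2}+C\mu_k^{\frac{n-2}{n-3}}.
\end{equation}

If $n\leq3$, then $Z$ is empty for large $k$, because $\H^0$ is the counting measure and $\mu_k\to0$. We then take $\Sigma'=X$ and $\chi=1$, and obtain \eqref{E:final} without its last term. In either case $k$ is good, with $K=K(\BC,q,I)$. This completes the proof. \qed

\begin{remark*}
For $n\geq4$, \eqref{E:final} shows that \eqref{E:thin} can be weakened to $\sum_k\mu_k^p<\infty$ for some $p<\frac{n-2}{n-3}$. One decreases $\theta$ and applies Proposition \ref{prop:decay} to the sequence $\mu_k^p$. In particular it is enough that $\H^{n-2}(\sing(M)\cap A_{2r,r})=O(r^{n-2}/|\log r|)$. For $n\leq3$ the proof only uses $\mu_k\to0$.
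\end{remark*}

\section{Proof of Theorems \ref{thm:2} \& \ref{thm:3}}\label{sec:23}

Let $M$ be an immersed minimal submanifold of any codimension with $\Phi_*<\infty$. Call $k$ \emph{$\Lambda$-smooth} if there is an annulus $\{||x|-a|<2/\Lambda\}\subset A_{2,1}$ in which $M_k$ agrees, as a varifold, with a smooth proper minimal immersion whose second fundamental form is bounded by $\Lambda$.

\begin{lemma}\label{lem:smooth}
For each $\Lambda$ there are $K<\infty$ and $\theta\in(0,1)$ such that $E_{k+1}\leq Kd_k^{(1+\theta)/2}$ for all large $\Lambda$-smooth $k$.
\end{lemma}

\begin{proof}
Otherwise there are $\Lambda$-smooth $k_j\to\infty$ with
\begin{equation}\label{E:contra}
E_{k_j+1}>j\,d_{k_j}^{(1+1/j)/2}.
\end{equation}
In the annulus $\{||x|-a_j|<1/\Lambda\}$, each point of the immersion has an intrinsic neighbourhood of uniform size which is a graph, with uniform bounds on all derivatives. The normal field $x^\perp$ solves the Jacobi equation. So interior estimates give $|x^\perp|+|\nabla^\perp x^\perp|\leq C\sqrt{d_{k_j}}$ in this annulus.

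Choose a slice $\Gamma_j$ there. It is a closed immersed submanifold of $S^{N-1}$, with uniform bounds on its curvature and all derivatives of its curvature. By \eqref{E:flux} and \eqref{E:H}, $\H^m(\Gamma_j)\to\Phi_*$ and $|H_{\Gamma_j}|\leq C\sqrt{d_{k_j}}$. Each component has area bounded below, so the number of components is bounded. By compactness of immersions with bounded area and curvature (see \cite{Bre15}), a subsequence converges smoothly after reparametrization to a closed minimal immersion $\Sigma$, of area $\Phi_*$. For large $j$, $\Gamma_j$ is the graph over $\Sigma$ of a section tending to zero in $C^2$.

Proposition \ref{prop:ls} with $\chi=1$ and \eqref{E:slice} now give $E_{k_j+1}\leq Cd_{k_j}^{(1+\theta)/2}$, with $C$ and $\theta$ independent of $j$. This contradicts \eqref{E:contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We claim there are $\Lambda$ and $\delta$ such that every large $k$ with $\bd(M_k,\BC)<\delta$ is $\Lambda$-smooth. If not, there are $k_j\to\infty$ such that $M_{k_j}\to\BC$ and $k_j$ is not $j$-smooth. As in Step 1 of Section \ref{sec:1}, after passing to a subsequence all $M_{k_j}$ are stable in one fixed annulus $R_4\subset A_{2,1}$. Theorem \ref{thm:mx} applies there with $S=\emptyset$, and gives a uniform curvature bound in $R_3$. This is a contradiction. Now use Lemma \ref{lem:smooth} and Proposition \ref{prop:decay}(b), with $\mu_k=0$.
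\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $I_k=\ind(M_k\cap A_{2,1})$ in case (i), and $I_k=\int_{M_k\cap A_{2,1}}|A_{M_k}|^n$ in case (ii). Both quantities are scale-invariant and superadditive, so $\sum_{T\leq k<2T}I_k=O(T)$. Hence there is an integer $I$ such that, for all large $T$, at least half of the integers $k\in[T,2T)$ have $I_k\leq I$. We claim that all large $k$ with $I_k\leq I$ are $\Lambda$-smooth, for a fixed $\Lambda$.

In case (i), any sequence of such $k$ tending to infinity has a subsequence along which the $M_k$ converge to a cone and are stable in a fixed annulus $R_4$. The set $S\subset R_4$ of Theorem \ref{thm:mx} is a union of radial segments. Since $n\leq7$, it must be empty. So the curvature is uniformly bounded in $R_3$ along the subsequence, and the claim follows by contradiction as before.

In case (ii) we use the small total curvature estimate (cf.\ \cite{And84}). It states that there are $\eps_0$ and $C$, depending only on $n$ and $N$, such that a smooth proper minimal immersion in $B_s(p)$ with $\int|A|^n<\eps_0$ has $|A|\leq C/s$ in $B_{s/2}(p)$. (Otherwise, point selection and rescaling would produce a minimal immersion with $|A|=1$ at one point and $\int|A|^n=0$.) Divide $A_{2,1}$ into a fixed number, greater than $I/\eps_0$, of annuli of equal width. One of them carries total curvature less than $\eps_0$, and the claim follows.

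Lemma \ref{lem:smooth} and Proposition \ref{prop:decay}(a), with $\mu_k=0$, give uniqueness and the rate. On some annulus the cone is a limit of smooth immersions with bounded area and curvature. By dilation invariance it is an immersed regular cone.
\end{proof}

\section{Proof of Theorem \ref{thm:4}}\label{sec:4}

We use a Jacobi field which exists only on a cover of the Clifford torus and is obstructed at third order. The function $\psi=(7\phi_1+\phi_2)/5$ is well defined modulo $2\pi$ on
\[
\R^2/\{2\pi(j,l): j,l\in\Z,\ 7j+l\in5\Z\},
\]
which is a $5$-fold cover of $\R^2/2\pi\Z^2$. Given a small function $z(t,\psi)$ on $[T,\infty)\times S^1$, even in $\psi$, consider the immersion
\[
(t,\phi_1,\phi_2)\mapsto e^t\big(\cos(\tfrac\pi4+\tfrac z2)e^{i\phi_1},\ \sin(\tfrac\pi4+\tfrac z2)e^{i\phi_2}\big)\in\mathbb C^2.
\]
Write $\dot z=\del_tz$, $z'=\del_\psi z$ and $\kappa=24/25$. The area element is
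\[
\tfrac12e^{3t}\sqrt{(1+\dot z^2/4)\cos^2z+(1+\kappa\sin z)(z')^2}.
\]
So the immersion is minimal if and only if
\[
\mathcal P(z):=\ddot z+3\dot z+4\mathcal N(z)+\mathcal R(z)=0.
\]
Here $\mathcal R$ is an analytic function of the $2$-jet of $z$, with no constant or linear term, which vanishes when $\dot z=\ddot z=\dot z'=0$. The operator $-\mathcal N$ is the Euler--Lagrange operator of
\[
\sqrt{\cos^2z+(1+\kappa\sin z)(z')^2}=1+\tfrac12Y+\tfrac\kappa2z(z')^2+\tfrac16z^4-\tfrac18Y^2+\cdots,
\]
where $Y=(z')^2-z^2$. Thus, up to terms of order four,
\[
\mathcal N(z)=z''+z+\kappa\big(zz''+\tfrac12(z')^2\big)-\tfrac12(Yz')'-\tfrac12Yz-\tfrac23z^3.
\]
Substitute $s\cos\psi+\frac\kappa2s^2\sin^2\psi$. The terms of order $s$ and $s^2$ cancel. At order $s^3$, the quadratic part of $\mathcal N$ contributes $\kappa^2(\frac18\cos\psi+\frac78\cos3\psi)$ and the cubic part contributes $-\frac23\cos3\psi$. Therefore
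\[
Z(s):=s\cos\psi+\tfrac\kappa2s^2\sin^2\psi+\big(\tfrac{7\kappa^2}{64}-\tfrac1{12}\big)s^3\cos3\psi
\]
satisfies $\mathcal N(Z(s))=\frac{\kappa^2}8s^3\cos\psi+O(s^4)$.

Let $s(t)=\sqrt3/(\kappa\sqrt t)$, which solves $3\dot s+\frac{\kappa^2}2s^3=0$. We seek
\[
z=Z\big(s(t)+a(t)\big)+w,
\]
with $w(t,\cdot)$ even and orthogonal to $\cos\psi$. Use the norms
\[
\|h\|_j=\sup_{t\geq T}t^{7/4}|h|_{C^{j,1/2}([t,t+1]\times S^1)},\qquad\|(a,w)\|=\sup_{t\geq T}t^{3/4}|a|+\|\dot a\|_1+\|w\|_2.
\]
Write
\[
\mathcal P(z)=(\mathcal Da)\cos\psi+\mathcal Lw+\mathcal Q(a,w),
\]
where
\[
\mathcal D=\big(\del_t+\tfrac3{2t}\big)(\del_t+3),\qquad\mathcal L=\del_t^2+3\del_t+4(\del_\psi^2+1).
\]
Since $\frac{3\kappa^2}2s^2=\frac9{2t}$, the remainder $\mathcal Q$ consists of:
\begin{itemize}
\item multiples of $\ddot s$, $\dot a/t$, $sa^2$, $a^3$ and $(s+a)^4$;
\item terms of at least second order which contain a $t$-derivative of $s+a$ or an entry of the $2$-jet of $w$.
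\end{itemize}
On the ball $\|(a,w)\|\leq1$, each of these is $O(t^{-2})$ in $C^{0,1/2}([t,t+1]\times S^1)$. The same is true of its derivative with respect to $(a,w)$ in any direction of unit norm. So on this ball $\mathcal Q$ has size and Lipschitz constant at most $CT^{-1/4}$, measured in $\|\cdot\|_0$.

The linear part has a right inverse on even functions, bounded independently of $T\geq2$. To solve $\mathcal Da=h$, put
\[
b(t)=t^{-3/2}\int_T^t\tau^{3/2}h(\tau)\,d\tau,\qquad a(t)=\int_T^te^{-3(t-\tau)}b(\tau)\,d\tau.
\]
If $\|h\|_0\leq1$, then $b=O(t^{-3/4})$, $\|\dot b\|_0\leq C$, and $\dot a=\int_T^te^{-3(t-\tau)}\dot b\,d\tau$. This gives the required bounds on $a$.

On the mode $\cos j\psi$, the indicial roots of $\mathcal L$ solve $\sigma^2+3\sigma+4(1-j^2)=0$, and $|\operatorname{Re}\sigma|\geq3/2$ for $j\neq1$. Hence $\mathcal L$ is invertible on $\R\times S^1$ on even functions orthogonal to $\cos\psi$, and data supported near time $\tau$ produce solutions decaying like $e^{-|t-\tau|}$. Extend the data across $t=T$ by reflection and a cutoff, decompose it by a partition of unity in $t$, and apply Schauder estimates. This gives the bound on $w$.

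For large $T$ the contraction mapping theorem now yields a solution of $\mathcal P(z)=0$. It is smooth by elliptic regularity, and
\[
z=\frac{\sqrt3}{\kappa\sqrt t}\cos\psi+O(t^{-3/4}).
\]
After a dilation we obtain a properly immersed minimal hypersurface in $\R^4\setminus\overline B_1$. Its rescalings converge smoothly to a $5$-fold cover of $\BC$, so \eqref{E:index} holds. A point $x$ on it has $\dist(x,\BC)=|x|\sin(|z|/2)$, which gives the stated rate with $c=\sqrt3/(2\kappa)$. \qed

\end{document}
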